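\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[ruled,vlined,linesnumbered]{algorithm2e}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}{Question}
\newcommand{\Ot}{\tilde O}
\newcommand{\eps}{\varepsilon}
\newcommand{\ball}{\mathit{ball}}
\newcommand{\key}{\mathit{key}}
\newcommand{\sq}{\rightsquigarrow}

\title{Multiplicative Approximations for APSP in Weighted Undirected Graphs:
Stretch $2$ in the Runtime of Stretch $7/3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a randomized combinatorial algorithm that approximates all distances of an undirected graph with non-negative real weights within a factor of $2$ in $\Ot(n^{7/3})$ time. For dense graphs this is the first combinatorial improvement on the $\Ot(n^{5/2})$ bound of Cohen and Zwick [SODA'97]. The best stretch known combinatorially in $\Ot(n^{7/3})$ time was $7/3$.

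With fast matrix multiplication and polynomially bounded integer weights, the same algorithm runs in $O(n^{2.1057})$ time, still with stretch exactly $2$. Under the current matrix multiplication bounds, the previous exponents were $2.1716$ for stretch $2$, by Saggi and Sapir [arXiv'26], and $2.1465$ for stretch $2+\eps$, by Dory, Forster, Kirkpatrick, Nazari, Vassilevska Williams and de Vos [SODA'24]. The exponent $2.1057$ was known for stretch $7/3+\eps$, by Roditty and Sapir [FSTTCS'25].

The main tool is a dichotomy. Either a vertex can leave the forwarding of its distance estimate to a sampled vertex with a comparable estimate, or, in an amortized sense, a small precomputed set of relays forwards it.
\end{abstract}

\section{Introduction}\label{intro}

The \textbf{A}ll-\textbf{P}airs \textbf{S}hortest \textbf{P}aths (\emph{APSP}) problem asks for the distance $\delta(u,v)$ between every two vertices of a graph with $n$ vertices and $m$ edges. Truly subcubic algorithms for weighted graphs were found recently~\cite{AVW}, but their exponents are close to $3$. Undirected graphs allow much faster algorithms for \textbf{A}ll-\textbf{P}airs \textbf{A}pproximate \textbf{S}hortest \textbf{P}aths (\emph{APASP}). An $(\alpha,\gamma)$-APASP is a matrix $d$ with $\delta(u,v)\le d[u,v]\le\alpha\,\delta(u,v)+\gamma$ for all $u,v$. When $\gamma=0$ it is an $\alpha$-APASP, and $\alpha$ is its \emph{stretch}.

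Stretch $2$ is the natural target. Any constant stretch below $2$ is as hard as Boolean matrix multiplication~\cite{DHZ}, while stretch $3$ takes only $\Ot(n^2)$ time~\cite{CZ}. Roditty and Sapir~\cite[Question 3]{RS} ask where the transition lies.

\begin{question}\label{q1}
How small can the stretch of an $\Ot(n^2)$-time algorithm for weighted graphs be?
\end{question}

In 1997, Cohen and Zwick~\cite{CZ} obtained stretch $7/3$ in $\Ot(n^{7/3})$ time and stretch $2$ in $\Ot(n^{5/2})$ time. Their algorithms are \emph{combinatorial}: they do not use fast matrix multiplication. On dense graphs, no combinatorial algorithm has since beaten the exponent $5/2$ for any stretch below $7/3$. The same gap appears among \emph{algebraic} algorithms, which do use it. The $(7/3+\eps)$-APASP of~\cite{RS} is polynomially faster than the best algorithms for stretch $2+\eps$~\cite{DFK} and stretch $2$~\cite{SS}.

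\begin{question}\label{q2}
In dense weighted graphs, can stretch $2$ be attained in the time known for stretch $7/3$?
\end{question}

We show that it can, in both settings (Theorem~\ref{thm:main} and Table~\ref{tab}). Let $\omega(r)$ be the exponent of multiplying an $n\times n^r$ matrix by an $n^r\times n$ matrix. For any $\beta\in(0,1/3]$, the exponent of our algebraic algorithm is
\[
\max\{2+\beta,\ \omega(1-2\beta)\},
\]
whereas that of the $(2+\eps)$-APASP of~\cite{DFK} is $\max\{2+\beta,\omega(1-\beta)\}$. The improvement therefore does not depend on the recent progress in matrix multiplication.

\begin{table}[t]
\centering\small\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|c|c|c|c|}\hline
\textbf{Stretch}&\textbf{Combinatorial}&\textbf{Algebraic, earlier bounds}&\textbf{Algebraic, current bounds}\\\hline\hline
$2$&$n^{5/2}$ \cite{CZ,BK}&$n^{2.2419}$ \cite{SS}&$n^{2.1716}$ \cite{SS}\\\hline
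$2+\eps$&--&$n^{2.2124}$ \cite{DFK}&$n^{2.1465}$ \cite{DFK}\\\hline
$7/3$&$n^{7/3}$ \cite{CZ,BK}&--&--\\\hline
$7/3+\eps$&--&$n^{2.1514}$ \cite{RS}&$n^{2.1057}$ \cite{RS}\\\hline\hline
$2$ (Section~\ref{main})&$n^{7/3}$&$n^{2.1514}$&$n^{2.1057}$\\\hline
\end{tabular}
\caption{Runtimes for dense weighted graphs. The algebraic entries assume constant $\eps$ and polynomially bounded integer weights. The last column substitutes the bounds of~\cite{Uzn,ABZ}, and the one before it uses the bounds that preceded~\cite{OAI}.}\label{tab}
\end{table}

We do not settle Question~\ref{q1}. Our runtimes also do not decrease with $m$, so the combinatorial one improves on the $\Ot(m\sqrt n+n^2)$ bound of Baswana and Kavitha~\cite{BK} only for $m$ above $n^{11/6}$.

\subsection{Related Work}

Baswana and Kavitha~\cite{BK} sped up both algorithms of Cohen and Zwick on sparser graphs, using the balls and pivots of Thorup and Zwick~\cite{TZ}. Akav and Roditty~\cite{AR} extended them to stretch $\frac{3\ell+4}{\ell+2}$ with $\ell+1$ sampled levels, and Roditty and Sapir~\cite{RS} gave the algebraic version of that family. In all these works stretch $2$ uses one level, and a second level raises the stretch to $7/3$. We start from the two-level algorithms of~\cite{BK,RS}. The operations of Section~\ref{pivots} are variants of theirs.

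Kavitha~\cite{Kav} and then Dory et al.~\cite{DFK} applied fast matrix multiplication to stretch $2+\eps$. Like~\cite{DFK}, we use the multi-source algorithm of Elkin and Neiman~\cite{EN}. Saggi and Sapir~\cite{SS} removed the $\eps$, at some cost in the exponent. They subtract quantities tied to pivot distances before taking approximate min-plus products. We borrow this idea in Section~\ref{minplus}, and apply it without a loss in the exponent. The current rectangular bounds~\cite{Uzn,ABZ} extend OpenAI's proof of $\omega\le9/4$~\cite{OAI}.

Discarding a vertex because a sampled vertex beats it in a pairwise comparison is a known technique. Chechik and Lifshitz~\cite{CL} use it for roundtrip distances. What is new here is the comparison of Section~\ref{delegate}, together with Lemma~\ref{lem:cover}, which shows that the surviving vertices are cheap to process.

Unweighted graphs are better understood. There, stretch $2$ takes $\Ot(n^{9/4})$ time combinatorially~\cite{Rod}, and the algorithms of~\cite{DFK,SY} now take $n^{2+o(1)}$ time, as noted in~\cite{SS}.

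\section{Toolkit}

\subsection{Basic graph notions}

Let $G=(V,E,w)$ be undirected, with non-negative weights. We may assume that $G$ is connected. Otherwise, join a new vertex to all others by edges of a weight $M$ that exceeds every finite distance, and read estimates of at least $2M$ as $\infty$. We write $u\sq v$ for a fixed shortest path and $W_1$ for the weight of its heaviest edge. We also view $w$ as a matrix, with $\infty$ on non-edges.

The algorithms keep a symmetric matrix $d$ of estimates. To \emph{update} $d[u,v]$ with a value is to replace $d[u,v]$ and $d[v,u]$ by that value if it is smaller. The notation $\Ot$ hides factors polylogarithmic in $n$, and \emph{w.h.p.} means with probability $1-n^{-K}$ for a constant $K$ of our choice. In Sections 2--6 we fix
\[
\eps=\tfrac1{100},\qquad \beta\in(0,\tfrac13],\qquad k=\lceil n^\beta\rceil .
\]
Since $k^3=O(n)$, we have $nk^4=O(n^2k)$.

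\subsection{Balls and pivots}\label{pivots}

Sample each vertex into $S_1$ with probability $1/k$, and each vertex of $S_1$ into $S_2$ with probability $1/k$, independently. For $i\in\{1,2\}$, the \emph{pivot} $p_i(u)$ is a vertex of $S_i$ nearest to $u$, and $r_i(u)=\delta(u,p_i(u))$. Thus $r_1(u)\le r_2(u)$ and $r_i(u)\le\delta(u,x)+r_i(x)$. Let
\[
\ball(u,S_i)=\{x\mid\delta(u,x)<r_i(u)\},\qquad \ball(u,S_1,S_2)=S_1\cap\ball(u,S_2).
\]
An edge $(x,y)$ is \emph{heavy} if $w(x,y)\ge\max\{r_2(x),r_2(y)\}$, and \emph{light} otherwise. Let $E_{S_2}$ be the set of light edges. A path is light if all its edges are. The next observation is standard~\cite{TZ,BK}.

\begin{observation}\label{obs:balls}
If $x\in\ball(u,S_2)$, then every shortest path from $u$ to $x$ is light. Moreover, w.h.p.:
\begin{enumerate}
\item $1\le|S_i|=\Ot(n/k^i)$, $|\ball(u,S_i)|=\Ot(k^i)$ and $|\ball(u,S_1,S_2)|=\Ot(k)$ for all $u$ and $i$;
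\item $|E_{S_2}|=\Ot(nk^2)$;
\item all pivots and balls, with their exact distances, are computed in $\Ot(m+nk^4)$ time.
\end{enumerate}
\end{observation}

\begin{proof}
If $(y,y')$ is an edge of the path, directed away from $u$, then $r_2(y)\ge r_2(u)-\delta(u,y)>\delta(y,x)\ge w(y,y')$. So the edge is light.

The sizes of $S_1,S_2$ follow from Chernoff bounds. In the order of distance from $u$, a ball precedes the first sampled vertex, which bounds its size. A vertex $y$ has at most $|\ball(y,S_2)|$ edges of weight below $r_2(y)$, which gives (2). The pivots take two runs of Dijkstra's algorithm. For $\ball(u,S_2)$, which contains the other two balls, run Dijkstra's algorithm from $u$ up to distance $r_2(u)$, and scan at each $y$ only the edges of weight below $r_2(y)$. This is correct by the first paragraph and takes $\Ot(k^4)$ time.
\end{proof}

A \emph{shortcut} is a pair $\{u,x\}$ with $x\in\ball(u,S_1)\cup\ball(u,S_1,S_2)\cup\{p_1(u)\}$. Its weight is the known value $\delta(u,x)$. There are $\Ot(nk)$ shortcuts. We use two operations, each of which takes $\Ot(n^2k)$ time.
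\begin{itemize}
\item \textsc{Extend}: for every shortcut $\{u,x\}$, in both directions, and every $v\in V$, update $d[u,v]$ with $\delta(u,x)+d[x,v]$.
\item \textsc{Search}: from every $s\in S_1$, run Dijkstra's algorithm on $E_{S_2}$ together with the edges $(s,x)$ of weight $d[s,x]$, for $x\in V$. Update $d[s,\cdot]$ with the result.
\end{itemize}

\subsection{Min-plus matrix multiplication}\label{minplus}

The min-plus product is $(A\star B)[x,z]=\min_y\{A[x,y]+B[y,z]\}$. We need an approximation whose error depends on how far the entries are from predicted values.

\begin{definition}
An \emph{adjusted product} of $A$ and $B$, with real vectors $(o_1,o_2,o_3)$ as \emph{offsets}, is any matrix $C\ge A\star B$ such that
\begin{equation}\label{eq:adj}
C[x,z]\le A'+B'+\eps\bigl(|A'-o_1(x)-o_2(y)|+|B'+o_2(y)-o_3(z)|\bigr)
\end{equation}
for all indices $x,y,z$ and all reals $A'\ge A[x,y]$ and $B'\ge B[y,z]$. We call the two absolute values the \emph{residuals}.
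\end{definition}

The exact product is an adjusted product for all offsets. A reader interested only in the combinatorial algorithm may therefore ignore them. The algebraic algorithm uses the following lemma, which is the scaling method of Zwick~\cite{Zwi} applied after a shift in the manner of~\cite{SS}.

\begin{lemma}\label{lem:product}
Suppose that one of the three dimensions is $\Ot(n^r)$ and the others are at most $n$. Suppose also that all offsets and finite entries are multiples of $1/4$, of absolute value at most $U$, where $U\ge2$. Then an adjusted product can be computed in $n^{\omega(r)+o(1)}\log U$ time.
\end{lemma}

\begin{proof}
Let $\hat A[x,y]=A[x,y]-o_1(x)-o_2(y)$ and $\hat B[y,z]=B[y,z]+o_2(y)-o_3(z)$. Consider each scale $s\in\{0,\frac14,\frac12,1,2,\dots\}$ up to $6U$. Replace the entries of $\hat A,\hat B$ of absolute value above $s$ by $\infty$. If $s>0$, round the other entries up to multiples of $\eps s/4$. Only $O(1)$ distinct values remain, so the min-plus product takes one Boolean product per pair of values. The exponent of these products does not depend on the order of the dimensions. Let $C[x,z]$ be the minimum over all scales, plus $o_1(x)+o_3(z)$.

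Entries were only increased, so $C\ge A\star B$. Fix $x,y,z$ with finite entries, and let $\mu=\max\{|\hat A[x,y]|,|\hat B[y,z]|\}$. Some scale satisfies $\mu\le s\le2\mu$, and its total rounding error is at most $\eps s/2\le\eps\mu$. This proves~\eqref{eq:adj} for $A'=A[x,y]$ and $B'=B[y,z]$. As $\eps<1$, the right side of~\eqref{eq:adj} is increasing in $A'$ and $B'$.
\end{proof}

The algebraic algorithm also uses two results from the literature.

\begin{theorem}[\cite{EN}; see also \cite{DFK,RS}]\label{thm:EN}
Given an undirected graph with weights in $\{0,\dots,W\}$ and a set $S$ of $\Ot(n^r)$ sources, $(1+\eps)$-approximate distances for $S\times V$ can be computed in $n^{\omega(r)+o(1)}\log^{O(1)}W$ time.
\end{theorem}

\begin{theorem}[\cite{Uzn,ABZ}]\label{thm:rect}
For $\frac12\le r\le1$, we have $\omega(r)\le1+r+\frac1{4r}$.
\end{theorem}

\section{Overview}

Our budget is $\Ot(n^2k)$ time, plus a few min-plus products in which one dimension is $\Ot(n/k^2)$. The main obstacle is a shortest path on which $v$ is joined to a vertex $x$ by one long edge, followed by a shorter path of weight $a$ from $x$ to $u$, where $x\in\ball(u,S_2)$. Stretch $2$ permits a detour of weight $2a$. For each $v$, every $x$ must thus forward its estimate to all such $u$, losing at most $2\delta(x,u)$. Doing so directly costs about $nk^2$ per $v$, and we can spend only about $nk$.

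A detour through a pivot goes there and back, so the pivot must lie within distance $a$ of the path. We use sampled vertices differently. Suppose that $x$ and a vertex $h$ are both within distance $a$ of a common vertex, and that $h$ is no farther from $v$ than $x$ is. The walk $v\sq h\sq x\sq u$ travels between $h$ and $x$ only once. It loses at most $2a$, although $h$ may be at distance $2a$ from $x$. If $x$ has about $k^2$ such vertices $h$, then a sample of density $1/k^2$ contains one, and a thin min-plus product does the work of $x$. Which vertices are relieved in this way depends on $v$.

Among the remaining vertices, only $\Ot(nk^2)$ pairs share a target. In Section~\ref{covers} we prove that \emph{every} such family can reach its targets through $\Ot(nk)$ relays in total, and that the relays can be computed before $v$ is known. Section~\ref{delegate} combines the two arguments.

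Section~\ref{main} handles all other shortest paths. With approximate products, it must also recover the factor $1+\eps$. We show that whenever the walk that we find has little slack, its pieces have weights close to known multiples of pivot distances. Adjusted products then have an error proportional to the slack.

\section{Warm-up: covering a cluster by relays}\label{covers}

The \emph{cluster} of $x$ is $C(x)=\{u\mid x\in\ball(u,S_2)\}$, sorted by distance from $x$, with ties broken by vertex index. Let $C_t(x)$ be its prefix of length $t$. By Observation~\ref{obs:balls}, $\sum_x|C(x)|=\Ot(nk^2)$.

For $u\in C(x)$, a vertex $z$ \emph{serves} $(x,u)$ if $\delta(z,u)\le\delta(x,u)$. It is a \emph{relay} for $(x,u)$ if $z=u$, or if $z\in S_1$ and $z$ serves $(x,u)$. A relay other than $u$ lies in $\ball(u,S_1,S_2)$. Hence each pair has $\Ot(k)$ relays, and each of them is $u$ or is joined to $u$ by a shortcut.

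A \emph{cover} of $C_t(x)$ is a set that contains a relay for $(x,u)$ for every $u\in C_t(x)$. Let $Y_t(x)$ be the cover found by the greedy set cover algorithm. It takes $\Ot(tk)$ time to compute, and its size is at most $1+\ln n$ times the minimum~\cite{Joh}. With each $z\in Y_t(x)$ we store
\[
\ell_t(x,z)=\min\{\delta(x,u)+\delta(u,z)\mid u\in C_t(x),\ z\text{ is a relay for }(x,u)\}\ \ge\ \delta(x,z).
\]
Every $u\in C_t(x)$ then has a relay $z\in Y_t(x)$ with
\begin{equation}\label{eq:relay}
\ell_t(x,z)+\delta(z,u)\le3\,\delta(x,u).
\end{equation}

\begin{lemma}\label{lem:cover}
W.h.p., the following holds simultaneously for all $X\subseteq V$ and all choices of prefix lengths $t(x)$, $x\in X$. If $N$ is the number of ordered pairs $(x,z)\in X^2$ with $C_{t(x)}(x)\cap C_{t(z)}(z)\ne\varnothing$, then
\[
\sum_{x\in X}|Y_{t(x)}(x)|=\Ot(nk+N/k).
\]
\end{lemma}

\begin{proof}
Condition on $S_2$. This fixes the clusters, and every vertex outside $S_2$ lies in $S_1$ independently with probability $\frac{1/k-1/k^2}{1-1/k^2}=\frac1{k+1}$. Let $\kappa=\lceil K'k\ln n\rceil$ for a large constant $K'$. For $R\subseteq V\setminus S_2$, define
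\[
\mathit{cost}(x,t,R)=\frac{|R|}k+\bigl|\{u\in C_t(x)\mid\text{fewer than $\kappa$ vertices of $R$ serve }(x,u)\}\bigr| .
\]
For every pair $(x,t)$, fix a set $R^*(x,t)$ of minimum cost. These $O(n^2)$ sets depend only on $S_2$. By Chernoff and union bounds, w.h.p.\ two properties hold for all $(x,t)$:
\begin{itemize}
\item $|R^*(x,t)\cap S_1|=O(|R^*(x,t)|/k+\log n)$;
\item if $u\in C_t(x)$ and at least $\kappa$ vertices of $R^*(x,t)$ serve $(x,u)$, then one of them lies in $S_1$.
\end{itemize}
The set $R^*(x,t)\cap S_1$, together with the vertices $u$ counted in the second term of the cost, is then a cover of $C_t(x)$. By the minimality of $R^*(x,t)$,
\begin{equation}\label{eq:cost}
|Y_t(x)|=O(\log n)\cdot\bigl(\mathit{cost}(x,t,R)+\log n\bigr)\qquad\text{for all $x$, $t$ and all }R\subseteq V\setminus S_2 .
\end{equation}

The rest of the proof is deterministic. Given $X$ and the lengths $t(x)$, let $R(x)$ be the set of $z\in X$ whose prefix meets the prefix of $x$. Each such $z$ lies in some $\ball(u,S_2)$, so it is not in $S_2$. Also, $\sum_{x\in X}|R(x)|=N$.

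Fix $u$, and sort the set $X_u=\{z\in X\mid u\in C_{t(z)}(z)\}$ by distance to $u$. For every $x\in X_u$ we have $X_u\subseteq R(x)$. If $x$ is not among the first $\kappa$ members of $X_u$, then all those members serve $(x,u)$. So $u$ is counted in $\mathit{cost}(x,t(x),R(x))$ for at most $\kappa$ vertices $x$. Therefore
\[
\sum_{x\in X}\mathit{cost}(x,t(x),R(x))\le N/k+n\kappa,
\]
and~\eqref{eq:cost} completes the proof.
\end{proof}

We keep one cover of each cluster for every \emph{level} $j\in\{0,\dots,J\}$, where $J=\lceil\log_2n\rceil$.
\begin{itemize}
\item If the greedy cover of the entire cluster has size at most $2^j$, set $t_j(x)=|C(x)|$ and $q_j(x)=\infty$. This always happens for $j=J$.
\item Otherwise, use binary search to find $t=t_j(x)$ with $|Y_t(x)|\le2^j<|Y_{t+1}(x)|$. The search starts from $0$ and $|C(x)|$ and keeps one endpoint of each kind, so it needs no monotonicity. Let $P_j(x)=C_{t+1}(x)$, and let $q_j(x)$ be the distance from $x$ to the last vertex of $P_j(x)$.
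\end{itemize}
Thus every $u\in C(x)$ with $\delta(x,u)<q_j(x)$ lies in $C_{t_j(x)}(x)$, and every $u\in P_j(x)$ has $\delta(x,u)\le q_j(x)$.

Two vertices $x,z$, possibly equal, are \emph{$j$-siblings} if $q_j(x)$ and $q_j(z)$ are finite and $P_j(x)\cap P_j(z)\ne\varnothing$. The covers take $\Ot(nk^3)$ time in total. All siblings are listed in $\Ot(nk^4)$ time, by examining the pairs inside each $\ball(u,S_2)$.

\section{Forwarding estimates to clusters}\label{delegate}

This section presents Algorithm~\ref{alg:fwd}. It begins by taking a copy $\phi$ of the current estimates, which stays fixed. A pair $(v,x)$ is \emph{$j$-active} if
\[
q_j(x)\le r_1(v)\le\phi[v,x]<\infty .
\]
For such a pair, let $\Delta_j(v,x)=\phi[v,x]-q_j(x)\ge0$, and define two keys:
\[
\key^-_j(v,x)=\phi[v,x]+q_j(x)+\tfrac14\Delta_j(v,x),\qquad
\key^+_j(v,x)=\phi[v,x]+q_j(x)+\tfrac12\Delta_j(v,x).
\]
The multiples of $\Delta_j$ absorb the errors of the adjusted products.

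\begin{algorithm}[ht]
\DontPrintSemicolon
\caption{\textsc{Forward}}\label{alg:fwd}
\KwIn{The balls and pivots, and a matrix $d\ge\delta$, which is updated in place.}
Set $\phi\leftarrow d$, and compute the covers and siblings of Section~\ref{covers}\;
Sample each vertex into $T$ with probability $1/k^2$, independently of all earlier choices\;
Compute the distances $\delta'(h,u)$ in the graph $(V,E_{S_2})$ for all $h\in T$ and $u\in V$\;
\For{$j\in\{0,\dots,J\}$}{
Let $T_j=\{h\in T\mid q_j(h)<\infty\}$\;
For $h\in T_j$, let $A[v,h]=\key^-_j(v,h)$ if $(v,h)$ is $j$-active, and $\infty$ otherwise\;
For $h\in T_j$, let $B[h,x]=0$ if $h,x$ are $j$-siblings, and $\infty$ otherwise\;
Let $M_j$ be an adjusted product of $A$ and $B$ with offsets $(2r_1,0,0)$\label{ln:test}\;
Mark a $j$-active pair $(v,x)$ as \emph{$j$-dominated} if $M_j[v,x]\le\key^+_j(v,x)$\;
Update $d$ with an adjusted product of $\phi[V,T_j]$ and $\delta'[T_j,V]$ with offsets $(4r_1,-3q_j,0)$\label{ln:hub}\;
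}
\For{$(v,x)$ with $r_1(v)\le\phi[v,x]<\infty$}{
Let $j(v,x)$ be the least $j$ for which $(v,x)$ is not $j$-active or is $j$-dominated\;
With $t=t_{j(v,x)}(x)$, update $d[v,z]$ with $\phi[v,x]+\ell_t(x,z)$ for every $z\in Y_t(x)$\label{ln:push}\;
}
\textsc{Extend}\;
\end{algorithm}

The level $j(v,x)$ exists, because no pair is $J$-active. We first bound the stretch, and then the cost of Line~\ref{ln:push}.

\begin{lemma}\label{lem:fwd-stretch}
If $x\in\ball(u,S_2)$ and $\delta(x,u)\le r_1(v)\le\phi[v,x]<\infty$, then Algorithm~\ref{alg:fwd} ends with $d[v,u]\le2\bigl(\phi[v,x]+\delta(x,u)\bigr)$.
\end{lemma}

\begin{proof}
Write $a=\delta(x,u)$, $f=\phi[v,x]$, $j=j(v,x)$ and $q=q_j$. Note that $u\in C(x)$ and $a\le f$.

If $a<q(x)$, then $u\in C_{t_j(x)}(x)$. By~\eqref{eq:relay}, Line~\ref{ln:push} and the final \textsc{Extend} give $d[v,u]\le f+3a\le2f+2a$.

Suppose that $q(x)\le a$. Then $(v,x)$ is $j$-active, so by the choice of $j$ it is $j$-dominated. Since $M_j\ge A\star B$, there is a $j$-sibling $h\in T_j$ of $x$ such that $(v,h)$ is $j$-active and
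\[
\key_j^-(v,h)\le\key_j^+(v,x).
\]
Take $u'\in P_j(h)\cap P_j(x)$. By Observation~\ref{obs:balls}, the three paths $h\sq u'$, $u'\sq x$ and $x\sq u$ are light. Hence $\delta'(h,u)\le q(h)+q(x)+a$.

Apply~\eqref{eq:adj} to Line~\ref{ln:hub} with $A'=\phi[v,h]$ and $B'=q(h)+q(x)+a$. Let $\Delta_h=\Delta_j(v,h)$ and $\Delta_x=\Delta_j(v,x)=f-q(x)$. From $q(h)\le r_1(v)\le\phi[v,h]$ and $q(x)\le a\le r_1(v)\le f$, the residuals satisfy
\[
|\phi[v,h]-4r_1(v)+3q(h)|\le3\Delta_h,\qquad |q(x)+a-2q(h)|\le2\Delta_h+2\Delta_x .
\]
Consequently,
\begin{align*}
d[v,u]&\le\bigl(\phi[v,h]+q(h)+5\eps\Delta_h\bigr)+q(x)+a+2\eps\Delta_x\\
&\le\key^-_j(v,h)+q(x)+a+2\eps\Delta_x&&\text{since }5\eps\le\tfrac14\\
&\le f+2q(x)+a+(\tfrac12+2\eps)\Delta_x&&\text{by the choice of }h\\
&\le 2f+q(x)+a&&\text{since }\tfrac12+2\eps\le1\\
&\le 2f+2a.&&\qedhere
\end{align*}
\end{proof}

\begin{lemma}\label{lem:fwd-time}
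W.h.p., Line~\ref{ln:push} performs $\Ot(nk)$ updates for every $v\in V$.
\end{lemma}

\begin{proof}
Fix $v$ and $j$. For a $j$-active pair $(v,x)$, let $D(x)$ be the set of $j$-siblings $z$ of $x$ such that $(v,z)$ is $j$-active and $\key_j^+(v,z)\le\key_j^+(v,x)$.

Suppose that some $h\in D(x)$ lies in $T$. In Line~\ref{ln:test}, the residuals for the indices $v,h,x$ are $|\key^-_j(v,h)-2r_1(v)|\le\frac54\Delta_j(v,h)$ and $0$. Hence
\[
M_j[v,x]\le\key_j^-(v,h)+\tfrac54\eps\,\Delta_j(v,h)\le\key_j^+(v,h)\le\key_j^+(v,x),
\]
and $(v,x)$ is $j$-dominated.

Let $X_j$ be the set of $x$ for which $(v,x)$ is $j$-active but not $j$-dominated. The sets $D(x)$ are determined before $T$ is sampled, and there are $\Ot(n^2)$ of them over all $v$ and $j$. So w.h.p.\ every $x\in X_j$ has $|D(x)|=O(k^2\log n)$.

If $x,z\in X_j$ are $j$-siblings, then $z\in D(x)$ or $x\in D(z)$. The number of ordered pairs of $j$-siblings in $X_j$ is therefore $N=\Ot(nk^2)$. Lemma~\ref{lem:cover}, applied to the prefixes $P_j(x)$, gives
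\[
2^j|X_j|\le\sum_{x\in X_j}|Y_{t_j(x)+1}(x)|=\Ot(nk+N/k)=\Ot(nk).
\]
That lemma holds for all families at once, so the dependence of $X_j$ and $P_j$ on $S_1$ is harmless.

A vertex $x$ with $j(v,x)=j+1$ lies in $X_j$ and causes at most $2^{j+1}$ updates. A vertex with $j(v,x)=0$ causes at most one. Summing over the $O(\log n)$ levels proves the claim.
\end{proof}

\begin{theorem}\label{thm:fwd}
Algorithm~\ref{alg:fwd} preserves $d\ge\delta$ and has the guarantee of Lemma~\ref{lem:fwd-stretch}. W.h.p.\ it takes $\Ot(n^2k)$ time, plus $O(\log n)$ adjusted products with inner dimension $\Ot(n/k^2)$.
\end{theorem}

\begin{proof}
We have $\phi\ge\delta$, $\delta'\ge\delta$ and $\ell_t\ge\delta$, and an adjusted product never underestimates. By the triangle inequality, every update preserves $d\ge\delta$.

The covers and siblings take $\Ot(nk^4)=\Ot(n^2k)$ time. W.h.p.\ $|T|=\Ot(n/k^2)$, so Dijkstra's algorithm computes $\delta'$ in $\Ot(|T|\cdot nk^2)=\Ot(n^2)$ time. Apart from its two products, each level takes $\Ot(n^2)$ time. Lemma~\ref{lem:fwd-time} bounds the last loop, and \textsc{Extend} takes $\Ot(n^2k)$ time.
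\end{proof}

\section{Multiplicative $2$-APASP}\label{main}

We now present the full algorithm. After a few rounds of \textsc{Extend} and \textsc{Search}, it calls \textsc{Forward}. It then estimates the distances from $S_2$, refines these estimates, and combines them through $S_2$.

\begin{algorithm}[ht]
\DontPrintSemicolon
\caption{$2$-APASP$(G=(V,E,w))$}\label{alg:main}
\KwIn{An undirected graph with non-negative weights.}
\KwOut{A $2$-APASP.}
Sample $S_1$ and $S_2$, and compute the pivots, the balls and $E_{S_2}$\;
Set $d\leftarrow w$. For all $u$, update $d[u,u]$ with $0$ and $d[u,p_2(u)]$ with $r_2(u)$\;
Repeat six times: \textsc{Extend}, then \textsc{Search}\label{ln:rounds}\;
\textsc{Forward}\;
Update $d$ with $(1+\eps)$-approximate distances for $S_2\times V$\label{ln:mssp}\;
\For{three rounds}{
\textsc{Search}\;
For all $i,i'\in\{0,\dots,6\}$, update $d$ with an adjusted product of $d[S_2,V]$ and $w$ with offsets $(0,\frac i2r_2,\frac{i'}2r_2)$\label{ln:cross}\;
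}
For all $i,i'\in\{0,\dots,6\}$, update $d$ with an adjusted product of $d[V,S_2]$ and $d[S_2,V]$ with offsets $(\frac i2r_2,0,\frac{i'}2r_2)$\label{ln:join}\;
\Return $d$\;
\end{algorithm}

As in Theorem~\ref{thm:fwd}, every update preserves $d\ge\delta$. For the upper bound, fix $u\ne v$ and a shortest path $u\sq v$, and let
\[
c=\delta(u,v)/2 .
\]
We must show that $d[u,v]\le4c$. We begin with two tools, one for Line~\ref{ln:rounds} and one for Lines~\ref{ln:cross} and~\ref{ln:join}.

A \emph{move} lengthens a walk in one of two ways. It appends a shortcut at either end, or, if one end lies in $S_1$, it appends a light path at the other end. \textsc{Extend} performs the first kind of move and \textsc{Search} performs the second. Induction on the rounds gives:

\begin{observation}\label{obs:moves}
Suppose that a walk between $x$ and $y$ is obtained from a single vertex or edge of $G$ by at most six moves. Then after Line~\ref{ln:rounds}, $d[x,y]$ is at most the weight of the walk.
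\end{observation}

The \emph{key vertices} of $u\sq v$ are $u$, $v$ and the endpoints of its heavy edges. Let
\[
\eta=c-\min\{r_2(z)\mid z\text{ is a key vertex}\}.
\]
Every key vertex $z$ has $r_2(z)\ge c-\eta$. Hence every heavy edge of the path has weight at least $c-\eta$. The path is \emph{aligned} if it has at most two heavy edges, $\eta\ge0$, and every key vertex $z$ satisfies
\[
r_2(z)\le c+3\eta\qquad\text{and}\qquad|\delta(u,z)-i_z\cdot c/2|\le3\eta\ \text{ for some }i_z\in\{0,\dots,4\}.
\]
The second condition always holds for $u$ and $v$, with $i_u=0$ and $i_v=4$.

\begin{lemma}\label{lem:aligned}
If $u\sq v$ is aligned, then $d[u,v]\le4c$.
\end{lemma}

\begin{proof}
Let $z$ be a key vertex with $r_2(z)=c-\eta$, and let $h=p_2(z)$. For each key vertex $x$, define
\[
L(x)=r_2(z)+\delta(z,x),\qquad e_x=2+|i_x-i_z|\le6,\qquad o(x)=\tfrac{e_x}2\,r_2(x).
\]
Since $\delta(z,x)=|\delta(u,x)-\delta(u,z)|$, we have $|L(x)-e_xc/2|\le7\eta$. Since $|r_2(x)-c|\le3\eta$, we have $|o(x)-e_xc/2|\le9\eta$. Thus
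\begin{equation}\label{eq:pred}
|L(x)-o(x)|\le16\eta .
\end{equation}

Initially $d[h,z]\le L(z)$. Follow the path from $z$ towards either end, maintaining a bound $d[h,x]\le L(x)+\theta$ at the key vertices, with $0\le\theta\le\eta$. \textsc{Search} carries this bound along a light segment without changing $\theta$, because $h\in S_1$.

To cross a heavy edge $(x,y)$, use Line~\ref{ln:cross} with $i=e_x$ and $i'=e_y$. In~\eqref{eq:adj}, take $A'=L(x)+\theta$ and $B'=w(x,y)=L(y)-L(x)$. By~\eqref{eq:pred}, the residuals are at most $17\eta$ and $32\eta$. So $\theta$ grows by at most $49\eps\eta$.

The entire path has at most two heavy edges, so three rounds reach both ends. We obtain $d[h,u]\le L(u)+\theta_u$ and $d[h,v]\le L(v)+\theta_v$, where $\theta_u+\theta_v\le98\eps\eta\le\eta$. In Line~\ref{ln:join}, with $i=e_u$ and $i'=e_v$, both residuals are at most $17\eta$. As $L(u)+L(v)=2r_2(z)+2c=4c-2\eta$,
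\[
d[u,v]\le4c-2\eta+98\eps\eta+34\eps\eta\le4c.\qedhere
\]
\end{proof}

If $u\sq v$ has exactly one heavy edge, we call it $(x,y)$, with $x$ on the side of $u$, and write $a=\delta(u,x)$ and $b=\delta(y,v)$. Then $a+w(x,y)+b=2c$, and the subpaths $u\sq x$ and $y\sq v$ are light. The side of $u$ is \emph{short} if $a<\max\{r_1(u),r_1(x)\}$, in which case $\{u,x\}$ is a shortcut. The side of $v$ is short if $b<\max\{r_1(v),r_1(y)\}$. The case tree is as follows.

\begin{itemize}
\item \textbf{Case (a):} some vertex $z\in u\sq v$ has $r_2(z)\le0.9c$.
\item \textbf{Case (b):} every $z\in u\sq v$ has $r_2(z)>0.9c$. Each heavy edge of the path then weighs more than $0.9c$, so there are at most two.
\begin{itemize}
\item \textbf{Case (b$_1$):} there is no heavy edge.
\item \textbf{Case (b$_2$):} there are two heavy edges.
\item \textbf{Case (b$_3$):} there is one heavy edge, and neither side is short.
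\item \textbf{Case (b$_4$):} there is one heavy edge, and some side is short.
\end{itemize}
\end{itemize}

\begin{lemma}\label{lem:a}
In Case (a), $d[u,v]\le4c$.
\end{lemma}

\begin{proof}
For $h=p_2(z)$ we have $\delta(u,h)+\delta(h,v)\le2c+2r_2(z)\le3.8c$. Line~\ref{ln:mssp}, followed by Line~\ref{ln:join} with $i=i'=0$, gives $d[u,v]\le(1+\eps)^2\cdot3.8c\le4c$.
\end{proof}

\begin{lemma}
In Case (b$_1$), $d[u,v]\le4c$.
\end{lemma}

\begin{proof}
We use Observation~\ref{obs:moves}. Suppose that $r_1(u)\le c$. Start from $u$ and append the shortcut to $p_1(u)$. Append the light path $u\sq v$ at the other end, and then the shortcut from $p_1(u)$ back to $u$. This walk joins $u$ and $v$ and weighs $2c+2r_1(u)\le4c$. The case $r_1(v)\le c$ is symmetric.

Otherwise, choose an edge $(x,y)$ of the path with $\delta(u,x)\le c$ and $\delta(y,v)\le c$. Then $x\in\ball(u,S_1)$ and $y\in\ball(v,S_1)$, so two moves give the exact distance.
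\end{proof}

\begin{lemma}
In Case (b$_2$), $d[u,v]\le4c$.
\end{lemma}

\begin{proof}
Let $(x_1,y_1)$ and $(x_2,y_2)$ be the heavy edges, in order from $u$. Each weighs at least $c-\eta$, and together they weigh at most $2c$. Hence $\eta\ge0$, each weighs at most $c+\eta$, and
\[
\delta(u,x_1)\le2\eta,\qquad c-\eta\le\delta(u,y_1)\le\delta(u,x_2)\le c+\eta,\qquad\delta(u,y_2)\ge2c-2\eta .
\]
The four endpoints have $r_2\le c+\eta$, since the edges are heavy. Also $r_2(u)\le\delta(u,x_1)+r_2(x_1)\le\delta(u,y_1)\le c+\eta$, and symmetrically $r_2(v)\le c+\eta$. So the path is aligned, and Lemma~\ref{lem:aligned} applies.
\end{proof}

\begin{lemma}
In Case (b$_3$), $d[u,v]\le4c$.
\end{lemma}

\begin{proof}
Here $r_1(u),r_1(x)\le a$ and $r_1(v),r_1(y)\le b$. By symmetry assume $b\le a$, so that $b\le c$. Start from the edge $(x,y)$, append the shortcut from $y$ to $p_1(y)$, and append the light path $x\sq u$. These two moves give a walk $Q$ between $u$ and $p_1(y)$ of weight $a+w(x,y)+r_1(y)\le2c$.

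\emph{Suppose that $a+b\le c$.} Append to $Q$ the shortcut from $u$ to $p_1(u)$, the shortcut from $p_1(y)$ to $y$, the light path $y\sq v$, and the shortcut from $p_1(u)$ to $u$. After six moves in all, the walk joins $u$ and $v$. Its weight is $2c+2r_1(u)+2r_1(y)\le2c+2(a+b)\le4c$.

\emph{Suppose that $r_2(v)>2b$.} As $\delta(v,p_1(y))\le b+r_1(y)\le2b$, we have $p_1(y)\in\ball(v,S_1,S_2)$. Appending this shortcut to $Q$ gives $d[u,v]\le2c+2b\le4c$.

We may now assume that $2b\ge r_2(v)>0.9c$. Together with $w(x,y)>0.9c$, this implies $a<c$. So if $r_2(u)>2a$, the previous argument with the sides exchanged gives $d[u,v]\le2c+2a\le4c$.

\emph{What remains is $a+b>c$, $r_2(u)\le2a$ and $r_2(v)\le2b$.} Then $r_2(x),r_2(y)\le w(x,y)<c$, so $\eta>0$. Each of $2a$, $2b$ and $w(x,y)$ is at least $c-\eta$. Since $a+w(x,y)+b=2c$, it follows that
\[
\frac{c-\eta}2\le a,b\le\frac{c+3\eta}2 .
\]
Thus $r_2(u),r_2(v)\le c+3\eta$, and the path is aligned with $i_x=1$ and $i_y=3$. Lemma~\ref{lem:aligned} applies.
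\end{proof}

The last case is the one that needs Section~\ref{delegate}.

\begin{lemma}\label{lem:b4}
In Case (b$_4$), $d[u,v]\le4c$.
\end{lemma}

\begin{proof}
By symmetry assume that the side of $v$ is short. Let $f=w(x,y)+b=\delta(v,x)$. Appending the shortcut $\{y,v\}$ to the edge $(x,y)$ gives a walk of weight $f$. Hence $\phi[v,x]=f$ when \textsc{Forward} is called.

\emph{Suppose that $r_1(v)\le c$.} Continue that walk with the shortcut from $v$ to $p_1(v)$, the light path $x\sq u$, and the shortcut from $p_1(v)$ to $v$. This gives $d[u,v]\le2c+2r_1(v)\le4c$.

Otherwise,
\[
c<r_1(v)\le r_2(v)\le b+r_2(y)\le f,\qquad\text{and so}\qquad a=2c-f<c<r_1(v).
\]

\emph{Suppose that $x\in\ball(u,S_2)$.} Then Lemma~\ref{lem:fwd-stretch} gives $d[u,v]\le2(f+a)=4c$.

\emph{What remains is $r_2(u)\le a$.} Then $\eta\ge c-a=f-c>0$, so $c-\eta\le a<c$ and $f\le c+\eta$. Since $w(x,y)\ge c-\eta$, we get $b=f-w(x,y)\le2\eta$. Finally, $r_2(u)<c$ and $r_2(x),r_2(y),r_2(v)\le f\le c+\eta$. The path is aligned with $i_x=2$ and $i_y=4$, and Lemma~\ref{lem:aligned} applies.
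\end{proof}

\begin{theorem}\label{thm:main}
W.h.p., Algorithm~\ref{alg:main} computes a $2$-APASP of an undirected graph within the following runtimes.
\begin{enumerate}
\item For non-negative real weights: $\Ot(n^{7/3})$, without fast matrix multiplication.
\item For weights in $\{0,\dots,W\}$, $W\ge2$, and any fixed $\beta\in(0,\frac13]$:
\[
\bigl(n^{2+\beta}+n^{\omega(1-2\beta)}\bigr)\,n^{o(1)}\log^{O(1)}W .
\]
For a suitable $\beta$ this is $O(n^{2.1057}\log^{O(1)}W)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Lemmas~\ref{lem:a}--\ref{lem:b4} cover the case tree, so $\delta\le d\le2\delta$. By Observation~\ref{obs:balls} and Theorem~\ref{thm:fwd}, the algorithm takes $\Ot(n^2k)$ time, plus Line~\ref{ln:mssp}, plus $O(\log n)$ adjusted products. In each product, one dimension is $\Ot(n/k^2)$ and the other two are $n$.

For (1), compute exact min-plus products directly, and implement Line~\ref{ln:mssp} by Dijkstra's algorithm from every vertex of $S_2$. Both take $\Ot(n^3/k^2)$ time. The choice $\beta=\frac13$ gives $\Ot(n^{7/3})$.

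For (2), round every estimate down to an integer when it is stored. Distances are integers, so $d\ge\delta$ is preserved, and no upper bound is harmed. All offsets and finite entries of the products are then multiples of $1/4$, of magnitude $n^{O(1)}W$. Lemma~\ref{lem:product} and Theorem~\ref{thm:EN}, with $r=1-2\beta$, give the stated runtime.

Finally, take $\beta=\frac{3-\sqrt3}{12}$, so that $r=\frac{3+\sqrt3}6$ and $\frac1{4r}=\frac{3-\sqrt3}4$. By Theorem~\ref{thm:rect},
\[
\omega(r)\le1+\frac{3+\sqrt3}6+\frac{3-\sqrt3}4=\frac{27-\sqrt3}{12}=2+\beta<2.1057 .\qedhere
\]
\end{proof}

The stretch analysis uses nothing about the samples except that $S_2\ne\varnothing$. Restarting whenever this fails or the time bound is exceeded turns (1) into a Las Vegas algorithm.

\section{Multiplicative and additive trade-offs}

Roditty and Sapir~\cite[Questions 4 and 5]{RS} ask which mixed guarantees with stretch below $2$ avoid the cost of Boolean matrix multiplication, and which guarantees share a runtime. Their averaging argument, applied to Theorem~\ref{thm:main}, gives the entire boundary for additive terms proportional to $W_1$ in a single runtime.

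\begin{corollary}
One matrix that is an $(\alpha,(4-2\alpha)W_1)$-APASP for every $\alpha\in[1,2]$ can be computed combinatorially in $\Ot(n^{7/3})$ time, w.h.p. For polynomially bounded integer weights and any constant $\eps'>0$, an $(\alpha+\eps',(4-2\alpha)W_1)$-APASP can be computed in $O(n^{2.1057})$ time, w.h.p.
\end{corollary}

\begin{proof}
Cohen and Zwick~\cite{CZ} compute a $(1,2W_1)$-APASP combinatorially in $\Ot(n^{7/3})$ time. The minimum of their estimate and ours is at most
\[
(\alpha-1)\cdot2\delta(u,v)+(2-\alpha)\bigl(\delta(u,v)+2W_1\bigr)=\alpha\,\delta(u,v)+(4-2\alpha)W_1 .
\]
For the second claim, use instead the $(1+\eps',2W_1)$-APASP of Saha and Ye~\cite{SY}. Its exponent is also $\max\{2+\beta,\omega(1-2\beta)\}$.
\end{proof}

The coefficient $4-2\alpha$ cannot be lowered without multiplying Boolean matrices in the same time. If $2\alpha+\gamma<4$, then an $(\alpha,\gamma W_1)$-APASP of an unweighted graph separates distance $2$ from distance at least $4$. On the three-layer graph of~\cite{DHZ}, this determines the Boolean product.

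\end{document}
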